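# Compensated compactness for one-dimensional elasticity with arbitrarily many inflection points

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the system $v_t=u_x$, $u_t=\sigma(v)_x$, we show that Tartar's commutation relation forces compactly supported Young measures to be Dirac masses whenever $\sigma$ is real-analytic, not affine, and $\int\sqrt{\sigma'}\,dv$ diverges at both ends of its domain. No sign condition on $\sigma''$ is needed. Under conditions at infinity only, we prove subsequential convergence of the physical vanishing viscosity limit for arbitrary finite-energy data. This covers every nonlinear polynomial with $\sigma'>0$. We also construct an explicit $C^\infty$ stress with two nondegenerate inflection points for which compactness fails and weak limits of classical solutions need not be solutions.

## 1. Introduction

Let $I$ be an open interval and let $\sigma\in C^\infty(I)$ satisfy $\sigma'>0$. We study
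$$v_t=u_x,\qquad u_t=\sigma(v)_x. \tag{1}$$
An *entropy pair* is a smooth map $E=(\eta,q)$ on $I\times\mathbb R$ with $q_u=-\eta_v$ and $q_v=-\sigma'\eta_u$. Write $E_1\wedge E_2=\eta_1q_2-\eta_2q_1$.

Consider approximate solutions with values in a compact set and entropy productions precompact in $H^{-1}_{\rm loc}$. By the div–curl lemma, their Young measures $\nu$ satisfy Tartar's relation
$$\langle E_1\wedge E_2\rangle=\langle E_1\rangle\wedge\langle E_2\rangle, \tag{2}$$
where $\langle\cdot\rangle$ denotes integration against $\nu$. Call $\sigma$ **rigid** if every compactly supported probability measure satisfying (2) for all entropy pairs is a Dirac mass. Rigidity gives strong compactness of such approximate solutions.

For a scalar conservation law, Tartar [18] proved compactness whenever the flux is affine on no interval. Whether the same holds for (1) is a question going back to that work. A companion question is whether viscous approximations of (1) converge for large data when $\sigma''$ changes sign several times.

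### Previous results

- DiPerna [5] proved rigidity when $\sigma''$ has no zero or a single zero. Serre [15] developed the method using entropies supported in half-planes. Gripenberg [8] and Chen–Li–Li [2] weakened DiPerna's hypotheses, while still restricting the convexity of $\sigma$.
- Unbounded sequences were treated by Lin [11], Shearer [17] and Serre–Shearer [16], for at most one inflection point.
- For data of small total variation, Bianchini–Bressan [1] need no convexity.
- Greenberg–Rascle [7], Greenberg–Peszek [6] and Peszek [13] constructed shock-free periodic solutions for special piecewise-defined stress laws. Krupa [10] recently constructed wild solutions for a smooth nonconvex law. These are required to satisfy only one entropy inequality.

I know of no earlier large-data compactness theorem allowing an arbitrary number of inflection points, and of no earlier counterexample with a $C^\infty$ stress that is affine on no interval.

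### New results

Call $\sigma$ **complete** if $\int\sqrt{\sigma'}\,dv$ diverges at both ends of $I$.

**Theorem A.** *Every complete, real-analytic, non-affine stress is rigid.*

This includes all non-affine analytic $\sigma$ on $\mathbb R$ with $\inf\sigma'>0$, and all supercritical van der Waals isotherms.

For the existence theorem take $I=\mathbb R$, put $\Sigma(v)=\int_0^v(\sigma-\sigma(0))$, and assume
$$v\sigma''(v)>0\ \text{ for large }|v|,\qquad \lim_{|v|\to\infty}\sigma'(v)=\infty,\qquad \sigma'\le C(1+\Sigma). \tag{G}$$
For $U=(v,u)$ let $e[U]=\int(\tfrac12u^2+\Sigma(v))\,dx$. Given $U_0$ with $e[U_0]<\infty$, take any $U_0^\varepsilon\in\bigcap_mH^m(\mathbb R)$ such that
$$U_0^\varepsilon\to U_0\text{ in }L^2,\qquad \limsup_{\varepsilon\to0} e[U_0^\varepsilon]\le e[U_0],\qquad \sup_\varepsilon\varepsilon\|\partial_xv_0^\varepsilon\|_{L^2}<\infty.$$
Mollification at scale $\varepsilon$ gives such data.

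**Theorem B.** *Let $\sigma$ satisfy (G) and be real-analytic, or merely rigid. Then*
$$v_t=u_x,\qquad u_t=\sigma(v)_x+\varepsilon u_{xx} \tag{3}$$
*has global smooth solutions $U^\varepsilon$ with data $U^\varepsilon_0$. As $\varepsilon\to0$, a subsequence converges almost everywhere, and in $L^p_{\rm loc}$ for $p<2$, to a global weak solution $U$ of (1) with data $U_0$. It satisfies $e[U(t)]\le e[U_0]$ for almost every $t$.*

Every non-affine polynomial with $\sigma'>0$ satisfies these hypotheses.

**Corollary C.** *Rigid stresses are residual in $\{\sigma\in C^\infty(\mathbb R):\sigma'>0\}$ for the Whitney $C^\infty$ topology. Hence the conclusion of Theorem B holds for a generic smooth stress in the open set defined by (G).*

The word "generic" cannot be removed from the first assertion.

**Theorem D.** *There is $\sigma\in C^\infty(\mathbb R)$, with $\sigma'$ bounded between positive constants and $\sigma''$ having exactly two zeros, both simple, with the following properties.*

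1. *System (1) has a nonconstant real-analytic solution that is periodic in both $t$ and $x$. In particular, $\sigma$ is not rigid.*
2. *For all $h_1,h_2\in C_c^\infty(\mathbb R)$ with $|h_j|\le\frac14$, the linear wave*
$$\bar v=h_1(\tfrac{x+t}2)+h_2(\tfrac{x-t}2),\qquad \bar u=h_1(\tfrac{x+t}2)-h_2(\tfrac{x-t}2)$$
*is a weak-star limit of uniformly bounded global smooth solutions of (1). If $h_2=0$ and $h_1\not\equiv0$, it is not a weak solution of (1).*

*Properties 1 and 2 also hold for a stress that satisfies (G) and has three inflection points, and for an incomplete real-analytic stress on $\mathbb R$.*

By DiPerna's theorem, two inflection points is the least possible number. The sequences in Theorem D have oscillating initial data. We do not decide whether the viscous limit can fail for fixed data and a non-rigid stress.

### Method

We start from the approach of Schrecker and Schulz [14] to genuinely nonlinear gases. They control entropies on an unbounded state space by propagating Cauchy data for the entropy equation from one fixed density. They then derive (2) at borderline integrability with the div–curl lemma of [4], and reduce measures of unbounded support. This dispenses with invariant regions, which are also unavailable here.

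Their final reduction uses the sign given by genuine nonlinearity. We replace that sign by a controllability property of the entropy equation (Section 3). We handle unbounded supports by Fourier analysis of the Cauchy data at the fixed strain (Section 4).

## 2. Entropy pairs

Let $r$ be a primitive of $\sqrt{\sigma'}$, with $r(0)=0$ under (G). Regard $c=\sqrt{\sigma'}$ as a function of $r$, and set
$$\alpha=\frac{c'}{2c}=\frac{\sigma''}{4c^3},\qquad w=\frac{r+u}2,\qquad z=\frac{r-u}2.$$
Then $\partial_w=\partial_r+\partial_u$ and $\partial_z=\partial_r-\partial_u$. For smooth solutions, (1) reads $w_t=cw_x$, $z_t=-cz_x$.

In Sections 2–5, except in the proof of Corollary C, we assume $\sigma$ complete. The state space is then the whole $(w,z)$ plane.

Write $\eta=c^{-1/2}(a+b)$ and $q=c^{1/2}(b-a)$. The entropy equations become
$$a_z=\alpha(w+z)\,b,\qquad b_w=\alpha(w+z)\,a, \tag{4}$$
and $E_1\wedge E_2=2(a_1b_2-a_2b_1)$.

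We use two reflections. The map $u\mapsto-u$ sends $(w,z,a,b)$ to $(z,w,b,a)$. The map $r\mapsto-r$ sends it to $(-z,-w,b,a)$ and replaces $\sigma(v)$ by $-\sigma(-v)$. Both preserve (2) and all our hypotheses.

By Picard iteration, (4) has a unique global smooth solution for smooth Cauchy data on a line $r=\text{const}$. The same holds for Goursat data, where $a$ is given on a line $z=\text{const}$ and $b$ on a line $w=\text{const}$. Integration along characteristics and Gronwall's inequality give
$$\max(|a|,|b|)(r,u)\le\Gamma(r)\sup_{|u'-u|\le|r|}\max(|a|,|b|)(0,u'),\qquad \Gamma(r)=\exp\Big|\int_0^r|\alpha|\Big|. \tag{5}$$
Let $\mathcal E$ be the space of entropy pairs whose Cauchy data on $r=0$ are bounded together with all their derivatives. It is invariant under $\partial_u$.

Separated solutions $(a,b)=e^{ku}(A,B)(r)$ satisfy
$$A'=kA+\alpha B,\qquad B'=-kB+\alpha A, \tag{6}$$
and therefore
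$$(|A|^2-|B|^2)'=2\operatorname{Re}k\,(|A|^2+|B|^2). \tag{7}$$
The next lemma is the usual construction of a Weyl solution.

**Lemma 1.** *There is a holomorphic function $S$ on $\operatorname{Re}k>0$, with $S(\bar k)=\overline{S(k)}$, such that the solution of (6) with $(A,B)(0)=(1,S(k))$ satisfies*
$$|B|<|A|\le\Gamma(r)e^{r\operatorname{Re}k}\qquad\text{for all }r\in\mathbb R.$$

*Proof.* By (7), the solution with $(A,B)(-n)=(1,0)$ has $|B|<|A|$ on $[-n,\infty)$. The functions $S_n(k)=B(0)/A(0)$ are thus holomorphic and bounded by $1$. Let $S$ be a locally uniform limit of a subsequence.

The corresponding solution has $|A|^2-|B|^2\ge0$ on $\mathbb R$. This quantity is strictly increasing, so it is positive. The bound on $A$ follows from $A'/A=k+\alpha B/A$. ∎

Write $S(i\xi)$ for the boundary values of $S$, which exist almost everywhere. For real $f\in C_c^\infty(\mathbb R)$ put $\hat f(k)=\int e^{-ku}f(u)\,du$. Using the solution from Lemma 1, define an entropy pair $E_f$ by
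$$(a,b)(r,u)=\frac1{2\pi}\int\hat f(i\xi)e^{i\xi u}(A,B)(i\xi,r)\,d\xi. \tag{8}$$
It is real, belongs to $\mathcal E$, and has $a=f(u)$ on $r=0$. Moreover,
$$f=0\text{ on }(-\infty,2s]\quad\Longrightarrow\quad E_f=0\text{ on }\{w\le s\}. \tag{9}$$
Indeed, for such $f$ we have $|\hat f(k)|\le Ce^{-2s\operatorname{Re}k}(1+|k|)^{-2}$ on $\operatorname{Re}k\ge0$. Moving the contour to $\operatorname{Re}k=\kappa$ bounds (8) by $C\Gamma(r)e^{2\kappa(w-s)}$. Now let $\kappa\to\infty$.

**Lemma 2.** *Fix $w_0\in\mathbb R$ and a compact interval $J$. For all small $\delta>0$ there are $E^\pm\in\mathcal E$ such that $E^+=0$ on $\{w\le w_0-\delta\}$, $E^-=0$ on $\{w\ge w_0+\delta\}$, and*
$$a^\pm>|b^\pm|\qquad\text{for }|w-w_0|<\delta,\ z\in J.$$

*Proof.* Enlarge $J$ to contain $[-w_0-1,-w_0+1]$, and put $s=w_0-\delta$ with $\delta<1$. Take $E^+=E_f$, where $f$ vanishes on $(-\infty,2s]$ and is positive and increasing on $(2s,2s+4\delta]$. By (4) and (9),
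$$b(w,z)=\int_s^w\alpha a\,dw',\qquad a(w,z)=f(2w)+\int_{-w}^z\alpha b\,dz'.$$
Hence $M(w)=\max_{z\in J}|a(w,z)|$ satisfies $M(w)\le f(2w)+C\int_s^wM$ on $[s,s+2\delta]$, with $C$ independent of $\delta$. Since $f$ increases, Gronwall's inequality gives $M(w)\le Cf(2w)$. Therefore
$$|b|+|a-f(2w)|\le C\delta f(2w),$$
which proves the claim for $E^+$. Composing the two reflections gives $E^-$. ∎

## 3. Rigidity

We first show that no wave of (4) stays in a characteristic strip forever. The argument is in the spirit of Borg-type theorems for reflectionless Dirac operators [3].

**Lemma 3.** *If $\alpha\not\equiv0$, every smooth solution of (4) on $\mathbb R^2$ supported in a strip $|z|\le L$ is zero.*

*Proof.* The support lies in $|u-r|\le2L$. Equations (4) give
$$(a^2+b^2)_u=(a^2-b^2)_r,$$
so $\int(a^2+b^2)\,dr$ is independent of $u$. Consequently $\iint_{|r-\rho|\le1}(a^2+b^2)\,du\,dr$ is bounded uniformly in $\rho$.

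The transform $(A,B)(k,r)=\int e^{-ku}(a,b)(r,u)\,du$ is entire in $k$ and solves (6). By Cauchy–Schwarz,
$$\int_{\rho-1}^{\rho+1}(|A|^2+|B|^2)\,dr\le C_ke^{-2\rho\operatorname{Re}k}.$$
Put $D=|A|^2-|B|^2$ and use (7). If $\operatorname{Re}k>0$, then $D$ is nondecreasing and its local averages tend to zero at $+\infty$. If $\operatorname{Re}k<0$, then $D$ is nonincreasing and its local averages tend to zero at $-\infty$. In both cases $D\le0$. By continuity, $|A|\le|B|$ for all $k\in\mathbb C$.

Suppose the solution is not zero. By uniqueness for the Cauchy problem, it is nontrivial on every line $r=\text{const}$, so $B(\cdot,r)\not\equiv0$. By Liouville's theorem, $A/B=\lambda(r)$ is independent of $k$. Wherever $B\ne0$, (6) gives
$$\lambda'=2k\lambda+\alpha(1-\lambda^2).$$
Varying $k$ shows that $\lambda\equiv0$. Then $\alpha\equiv0$, a contradiction. ∎

The next lemma is the only place where analyticity is used.

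**Lemma 4.** *Let $\alpha\not\equiv0$ be real-analytic on $\mathbb R$. Let $s_1<s_2<s_3$, let $J=[z_-,z_+]$ with $z_-<z_+$, and let $E_0$ be an entropy pair. There are entropy pairs vanishing on $\{w\le s_1\}$ that converge to $E_0$ uniformly on $[s_2,s_3]\times J$.*

*Proof.* For smooth $f$ vanishing on $(-\infty,s_1]$, solve (4) with $a(w,z_-)=f(w)$ and $b(s_1,z)=0$. The solution vanishes for $w\le s_1$. As a function with values in $C(J)$, $b(w)=b(w,\cdot)$ satisfies
$$\dot b=\mathcal A(w)b+f(w)\,\alpha(w+\cdot), \tag{10}$$
where
$$(\mathcal A(w)b)(z)=\alpha(w+z)\int_{z_-}^z\alpha(w+z')b(z')\,dz'.$$

We claim that the states $b(s_2)$ obtained from $f\in C_c^\infty(s_1,s_2)$ are dense in $C(J)$. Let $m$ be a finite signed measure on $J$ annihilating them. By Hahn–Banach, it suffices to show $m=0$.

Solve $\dot m_w=-\mathcal A(w)^*m_w$ on $\mathbb R$ with $m_{s_2}=m$. The map $w\mapsto\mathcal A(w)$ is real-analytic in operator norm. Hence $w\mapsto m_w$ and
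$$\gamma(w)=\int_J\alpha(w+z)\,m_w(dz)$$
are real-analytic on $\mathbb R$. By (10),
$$0=\int_J b(s_2)\,dm=\int f\gamma\,dw\qquad\text{for all }f\in C_c^\infty(s_1,s_2).$$
So $\gamma$ vanishes on $(s_1,s_2)$, and therefore on $\mathbb R$.

Extend $m_w$ by zero outside $J$, and define distributions on $\mathbb R^2$ by
$$b^*=m_w(dz)\,dw,\qquad a^*(w,z)=-\int_{(z,\infty)}\alpha(w+z')\,m_w(dz').$$
Because $\gamma\equiv0$, both are supported in $\mathbb R\times J$. By definition $a^*_z=\alpha b^*$, and the equation for $m_w$ says $b^*_w=\alpha a^*$.

Mollify in the $u$ direction, which commutes with (4). The function $a^*$ is locally bounded, and $b^*$ is the sum of $m(dz)\,dw$ and a locally bounded function. Since $z=(r-u)/2$, the mollified pair has locally bounded $u$-derivatives of all orders. By (4) it is smooth, and by Lemma 3 it is zero. Removing the mollification gives $b^*=0$, hence $m=0$. This proves the claim.

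Now choose a smooth $f$ that vanishes for $w\le s_1$ and equals $a_0(w,z_-)$ for $w\ge s_2$. By the claim, adding an element of $C_c^\infty(s_1,s_2)$ makes $b(s_2)-b_0(s_2)$ arbitrarily small in $C(J)$. For $w\ge s_2$, the difference $b-b_0$ solves (10) without forcing, and $a-a_0=\int_{z_-}^z\alpha(b-b_0)\,dz'$. Gronwall's inequality finishes the proof. ∎

**Proof of Theorem A.** Let $\nu$ be compactly supported and satisfy (2). Let $w_-$ and $w_+$ be the minimum and maximum of $w$ on its support, and let $J$ contain the $z$-projection of the support. Suppose $w_-<w_+$.

Take $\delta$ small, with $s_1=w_-+\delta<s_2=w_+-\delta$. Lemma 2 at $w_+$ gives $E^+$ vanishing on $\{w\le s_2\}$. Lemma 2 at $w_-$ gives $E^-$ vanishing on $\{w\ge s_1\}$. Both satisfy $\langle\eta^\pm\rangle>0$.

Let $E$ be any entropy pair vanishing on $\{w\le s_1\}$. Then $E\wedge E^-=E^+\wedge E^-=0$ identically. As in [15], relation (2) shows that $\langle E\rangle$ and $\langle E^+\rangle$ are both parallel to the nonzero vector $\langle E^-\rangle$. Applying (2) again gives
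$$\langle E\wedge E^+\rangle=0.$$
By Lemma 4, we may let $E$ converge uniformly on $[s_2,w_+]\times J$ to any constant pair $E_0\in\mathbb R^2$. Thus $E_0\wedge\langle E^+\rangle=0$ for every $E_0$, contradicting $\langle\eta^+\rangle>0$.

So $w$ is constant on the support. By reflection, so is $z$. ∎

**Proof of Corollary C.** Let $\mathcal F_n$ be the set of stresses for which some probability measure satisfying (2) is supported in $\{|v|,|u|\le n\}$ and has variance at least $1/n$. The non-rigid stresses form $\bigcup_n\mathcal F_n$.

On this square, an entropy pair is determined by its Cauchy data at $v=0$ and by $\sigma|_{[-n,n]}$. It depends continuously on the latter. Hence membership in $\mathcal F_n$ depends only on $\sigma|_{[-n,n]}$, and weak compactness of probability measures shows that $\mathcal F_n$ is closed.

Any $\sigma$ is a limit in $C^\infty[-n-1,n+1]$ of polynomials $P$ with $P'=Q^2+\delta$, where $Q$ is a nonconstant polynomial and $\delta>0$. Each such $P$ is rigid by Theorem A. Take $\chi\in C_c^\infty(-n-1,n+1)$ equal to $1$ on $[-n,n]$. Then $\sigma+\chi(P-\sigma)$ tends to $\sigma$ and lies outside $\mathcal F_n$. So $\mathcal F_n$ is nowhere dense. ∎

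## 4. Finite-energy measures have compact support

Assume (G). Then $\inf c>0$, and $\alpha=(\log c^{1/2})'$ has the sign of $r$ for large $|r|$. Hence $\Gamma\le Cc^{1/2}$. By (5), every $E\in\mathcal E$ satisfies
$$|\partial_u^j\eta|\le C_j,\qquad|\partial_u^jq|\le C_jc\qquad(j\ge0). \tag{11}$$

**Proposition 5.** *Assume (G). Let $\nu$ be a probability measure with $\langle|u|+|r|+c\rangle<\infty$ that satisfies (2) for all pairs in $\mathcal E$. Then $\nu$ has compact support.*

*Proof.* **Step 1: low frequencies.** We show that
$$1+S(\kappa)\to0,\qquad\frac{1+S(\kappa)}\kappa\to\infty\qquad\text{as }\kappa\downarrow0. \tag{12}$$
For the real solution from Lemma 1 with $k=\kappa$, put
$$Y=-\frac\eta q=\frac{A+B}{c(A-B)}.$$
As a function of $v$, this is a positive solution on all of $\mathbb R$ of
$$\frac{dY}{dv}=\kappa(1-\sigma'Y^2).$$

Given $\delta>0$, choose $v_\delta<0$ with $\sigma'\ge\delta^{-2}$ on $(-\infty,v_\delta]$. Then $Y\le\delta$ on that half-line, since otherwise $Y$ would blow up at a finite point to the left. Thus $Y\le\delta+\kappa|v_\delta|$ on $(-\infty,0]$. It follows that $\sup_{v\le0}Y\to0$ as $\kappa\to0$.

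Integrating the equation over $[-\rho,0]$ now gives $\liminf_{\kappa\to0} Y(0)/\kappa\ge\rho$ for every $\rho>0$. Since $1+S=2cY/(1+cY)$ at $v=0$, (12) follows.

**Step 2: the vectors $\langle E_f\rangle$ span $\mathbb R^2$.** Consider the two complex entropy pairs with Cauchy data $(a,b)=e^{i\xi u}(1,0)$ and $e^{i\xi u}(0,1)$. Let $N(\xi)$ be the matrix whose columns are their means. By (5), $N$ is bounded and continuous. With $c_0=c(0)$,
$$N(0)=\begin{pmatrix}c_0^{-1/2}&c_0^{-1/2}\\-c_0^{1/2}&c_0^{1/2}\end{pmatrix}.$$
Applying (5) to the data $e^{i\xi u}-1$ shows that the first row satisfies
$$|N_{1j}(\xi)-N_{1j}(0)|\le C|\xi|\,\langle|u|+|r|\rangle. \tag{13}$$
By (8) and Fubini's theorem,
$$\langle E_f\rangle=\frac1{2\pi}\int\hat f(i\xi)\,N(\xi)\binom1{S(i\xi)}\,d\xi. \tag{14}$$

Suppose a nonzero row vector $\ell=(\ell_1,\ell_2)$ annihilates every $\langle E_f\rangle$, and write $\ell N=(n_1,n_2)$. Then $n_1+n_2S(i\xi)=0$ almost everywhere, so $|n_1|\le|n_2|$. Since $N(0)$ is invertible, $n_2(0)\ne0$.

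Near zero, $S(i\xi)$ therefore agrees almost everywhere with the continuous function $-n_1/n_2$. The Poisson formula and the first limit in (12) give $n_1(0)=n_2(0)$, that is, $\ell_2=0$. By (13), $|1+S(i\xi)|\le C|\xi|$ almost everywhere near zero, and hence almost everywhere on $\mathbb R$.

For each $\delta>0$, the function $(1+S(k))/(k+\delta)$ is bounded and holomorphic, with boundary modulus at most $C$. It is therefore bounded by $C$. Letting $\delta\to0$ gives $|1+S(\kappa)|\le C\kappa$, contradicting the second limit in (12). So the vectors $\langle E_f\rangle$ span $\mathbb R^2$.

Choose two pairs $E_f$ with independent means. By (9), both vanish on $\{w\le-L\}$ for some $L>0$. By (2), any $E\in\mathcal E$ supported in that half-plane has zero mean. Using the reflections and increasing $L$, we obtain
$$\langle E\rangle=0\ \text{ if }E\in\mathcal E\text{ is supported in one of }\{\pm w\ge L\},\ \{\pm z\ge L\}. \tag{15}$$

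**Step 3: $u$ is bounded on the support.** Let $H^\infty$ be the algebra of boundary values of bounded holomorphic functions on $\operatorname{Re}k>0$. By the Paley–Wiener characterization, $g\in L^\infty(\mathbb R)$ lies in $H^\infty$ exactly when
$$\int\hat f(i\xi)g(\xi)\,d\xi=0\qquad\text{for all }f\in C_c^\infty(0,\infty).$$
In particular, $H^\infty$ is closed under bounded almost everywhere convergence.

Let $\tilde S$ be the function of Lemma 1 for the reflected stress. For $f\in C_c^\infty(2L,\infty)$, the pair $E_f$ is supported in $\{w\ge L\}$. Its counterpart under $r\mapsto-r$ has $(\tilde S,1)$ in place of $(1,S)$ and is supported in $\{-z\ge L\}$. By (14) and (15), all entries of
$$e^{-2iL\xi}N(\xi)\begin{pmatrix}1&\tilde S(i\xi)\\S(i\xi)&1\end{pmatrix}$$
belong to $H^\infty$.

The Wronskian of (6) is constant, so (2), extended bilinearly to complex pairs, gives $\det N(\xi)=2\langle e^{2i\xi u}\rangle$. Taking determinants, we find
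$$(1-S\tilde S)\,g\in H^\infty,\qquad\text{where } g(\xi)=\langle e^{2i\xi(u-2L)}\rangle.$$

For $0<\theta<1$ we have $(1-\theta S\tilde S)^{-1}\in H^\infty$. The quotients $(1-S\tilde S)/(1-\theta S\tilde S)$ have modulus at most $2$. They tend to $1$ almost everywhere as $\theta\uparrow1$, because the nonzero $H^\infty$ function $1-S\tilde S$ vanishes only on a null set. Hence $g\in H^\infty$.

This says that $\langle f(2u-4L)\rangle=0$ for all $f\in C_c^\infty(0,\infty)$. So $u\le2L$ on the support, and by reflection $|u|\le2L$.

**Step 4: $w$ is bounded on the support.** Choose $r_0>0$ with $\alpha>0$ on $(r_0,\infty)$. Suppose the support contains a point with $w=w_0>L+1+r_0/2$. Apply Lemma 2 with $\delta<1$ and $J=[w_0-1-2L,\,w_0+1+2L]$.

The rectangle $Q=(w_0-\delta,w_0+\delta)\times J$ contains every point of the support with $|w-w_0|<\delta$. Thus $\nu(Q)>0$. On $Q$ we have $\alpha>0$, so
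$$b^+=\int_{w_0-\delta}^w\alpha a^+\,dw'>0,\qquad b^-=-\int_w^{w_0+\delta}\alpha a^-\,dw'<0.$$
Hence $E^+\wedge E^-=2(a^+b^--a^-b^+)$ is negative on $Q$. It vanishes for $|w-w_0|\ge\delta$, so its mean is negative. But $\langle E^+\rangle=0$ by (15), contradicting (2).

Thus $w$ is bounded above on the support, and by reflection also below. ∎

## 5. Proof of Theorem B

By Theorem A we may assume that $\sigma$ is rigid. Normalize $\sigma(0)=0$. Condition (G) gives $v^2\le C\Sigma$. Multiplying $\sigma'\le C(1+\Sigma)$ by $|\sigma|$ and integrating gives $|\sigma|\le C(1+\Sigma)$. Also $r^2\le v\sigma(v)$ by Cauchy–Schwarz. Therefore
$$c^2+|\sigma|+|r|\le C(1+\Sigma). \tag{16}$$

**Viscous solutions.** Smooth Sobolev solutions of (3) satisfy the energy identity and an identity of Kanel' type [9]:
$$\frac d{dt}\int\Big(\frac{u^2}2+\Sigma\Big)dx=-\varepsilon\int u_x^2\,dx,\qquad
\frac d{dt}\int\Big(\frac{(u-\varepsilon v_x)^2}2+\Sigma\Big)dx=-\varepsilon\int r_x^2\,dx.$$
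Hence, uniformly for small $\varepsilon$,
$$\sup_t\big(e[U^\varepsilon]+\varepsilon^2\|v_x\|_{L^2}^2\big)+\varepsilon\iint(u_x^2+r_x^2)\,dx\,dt\le C. \tag{17}$$

Local solutions in $H^m$, $m\ge2$, are obtained by contraction: given $v$, solve the heat equation for $u$ and replace $v$ by $v_0^\varepsilon+\int_0^tu_x$. For fixed $\varepsilon$, (17) bounds $\|v\|_{L^\infty}$. The $H^m$ energy estimate and the composition inequality for $\sigma(v)$ give
$$\frac d{dt}\|U\|_{H^m}^2\le C(m,\varepsilon,\|v\|_{L^\infty})\,\|U\|_{H^m}^2.$$
So the solutions are global and smooth.

**The commutation relation.** For $E\in\mathcal E$,
$$\eta(U^\varepsilon)_t+q(U^\varepsilon)_x=\varepsilon(\eta_uu_x)_x-\varepsilon\eta_{uu}u_x^2-\varepsilon\eta_{ur}u_xr_x.$$
By (11), the coefficients $\eta_u$, $\eta_{uu}$ and $\eta_{ur}=-q_{uu}/c$ are bounded. By (17), the first term on the right tends to zero in $H^{-1}$, and the others are bounded in $L^1$. The entropy production is therefore precompact in $W^{-1,p}_{\rm loc}$ for $1<p<2$.

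We use the following theorem of Conti, Dolzmann and Müller [4]. Let two sequences of vector fields converge weakly in $L^2$ on a bounded Lipschitz domain. Suppose the divergence of the first and the curl of the second are precompact in $(W_0^{1,\infty})^*$, and their scalar product is equi-integrable. Then the product converges in distributions to the product of the limits.

By (11), (16) and (17), the sequences $E_j(U^\varepsilon)$ and $(E_1\wedge E_2)(U^\varepsilon)$ are all bounded in $L^2_{\rm loc}$. So the theorem applies to $(\eta_1,q_1)$ and $(q_2,-\eta_2)$. Let $\nu_{t,x}$ be the Young measure of a subsequence. For each $E_1,E_2\in\mathcal E$, it satisfies (2) for almost every $(t,x)$. Also $\langle u^2+\Sigma\rangle<\infty$ almost everywhere.

Choose a countable family of $C_c^\infty$ Cauchy data that is dense in $C_0(\mathbb R;\mathbb R^2)$. Outside one null set, (2) holds for all pairs from this family. The data of any element of $\mathcal E$ are a bounded, locally uniform limit of members of the family. By (5) and dominated convergence, (2) then holds on all of $\mathcal E$.

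By (16) and Proposition 5, almost every $\nu_{t,x}$ has compact support. On a compact set, every entropy pair agrees with an element of $\mathcal E$, obtained by cutting off its Cauchy data. Rigidity therefore makes $\nu_{t,x}$ a Dirac mass. A further subsequence converges almost everywhere, and in $L^p_{\rm loc}$ for $p<2$, to some $U$.

**Passage to the limit.** It remains to show that $\sigma(v^\varepsilon)$ is locally equi-integrable. For $\chi\in C_c^\infty(\mathbb R)$ put $X=\int_{-\infty}^x\chi v$. Then $X$ is uniformly bounded and $X_t=\chi u-\int_{-\infty}^x\chi'u$. By (3),
$$\frac d{dt}\int\chi uX\,dx=\int\chi uX_t\,dx-\int(\sigma(v)+\varepsilon u_x)(\chi^2v+\chi'X)\,dx.$$
Integrating in time and using (16) and (17), we obtain
$$\int_0^T\!\!\int\chi^2\,v\,\sigma(v)\,dx\,dt\le C(\chi,T).$$
Since $v\sigma(v)=|v||\sigma(v)|$, this gives the equi-integrability. Thus $\sigma(v^\varepsilon)\to\sigma(v)$ in $L^1_{\rm loc}([0,\infty)\times\mathbb R)$, and $U$ is a weak solution with data $U_0$. Fatou's lemma gives the energy inequality. ∎

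## 6. Proof of Theorem D

We choose a stress for which (4) is explicitly solvable. Its coefficient $\alpha$ is a potential of von Neumann–Wigner type, obtained from $\alpha=0$ by a binary Darboux transformation (see [12] for this technique). All the identities we need are verified directly.

### The stress

Let $\Lambda$ be a large constant, to be fixed below. For $|r|\le9/2$ put $d_\pm=\Lambda+r\pm\sin r$ and
$$v=r-\frac{4(1+\cos r)}{d_-},\qquad\sigma=r-\frac{4(1-\cos r)}{d_+},\qquad c=\Big(\frac{d_-}{d_+}\Big)^2. \tag{18}$$
Differentiation gives
$$\frac{dv}{dr}=\Big(1+\frac{2\sin r}{d_-}\Big)^2=\frac1c,\qquad\frac{d\sigma}{dr}=\Big(1-\frac{2\sin r}{d_+}\Big)^2=c.$$
So (18) defines a stress with $\sigma'(v)=c^2$, in agreement with our notation. Moreover,
$$\alpha=\frac{2(\sin r-(\Lambda+r)\cos r)}{d_+d_-}.$$
As $\Lambda\to\infty$, $\Lambda\alpha\to-2\cos r$ in $C^1[-9/2,9/2]$. Since $9/2<3\pi/2$, for large $\Lambda$ the function $\alpha$ has exactly two zeros in this interval. Both are simple, and $\alpha$ is positive at the endpoints.

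The three stresses in Theorem D are different extensions of (18). In the first two we extend $\alpha$ and recover the stress from $c'=2\alpha c$, $dv=dr/c$ and $d\sigma=c\,dr$.

- Extend $\alpha$ smoothly so that it is positive and integrable outside the interval. Then $\sigma'$ is bounded between positive constants and $\sigma''$ has exactly two zeros.
- Extend $\alpha$ with one further simple zero, and with $\alpha=1/(4r)$ for large $|r|$. Then $\sigma$ is a cubic polynomial near each end of $\mathbb R$, and (G) holds.
- Take $\Lambda=1-r_*$, where $r_*=\pi/2-2\pi j$ and $j$ is a large integer, and use (18) on all of $(r_*,\infty)$. There $d_\pm>0$, and $v$ ranges over $\mathbb R$ because $d_-(r_*)=0$. This stress is real-analytic and incomplete.

Our solutions will stay in $|r|\le9/2$, so they serve for all three.

### Explicit solutions

Identify $\mathbb C$ with $\mathbb R^2$, and regard $\phi(w)=e^{iw}$ and $\psi(z)=e^{-iz}$ as real column vectors. Let $R$ be rotation through the angle $u/2$. Then
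$$R^T\phi=(\cos\tfrac r2,\ \sin\tfrac r2),\qquad R^T\psi=(\cos\tfrac r2,\ -\sin\tfrac r2).$$
The symmetric matrix $\Omega=\frac12R\operatorname{diag}(d_+,d_-)R^T$ satisfies
$$R^T\Omega_rR=\begin{pmatrix}\cos^2\frac r2&0\\0&\sin^2\frac r2\end{pmatrix},\qquad R^T\Omega_uR=\frac{\sin r}2\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Hence $\Omega_w=\phi\phi^T$ and $\Omega_z=\psi\psi^T$.

Given real functions $f(w)$ and $g(z)$, choose $\omega$ with $\omega_w=f\phi$ and $\omega_z=g\psi$. Put
$$K=\Omega^{-1}\omega,\qquad a=f-\phi\cdot K,\qquad b=g-\psi\cdot K.$$
Differentiating $\Omega K=\omega$ gives
$$K_w=a\,\Omega^{-1}\phi,\qquad K_z=b\,\Omega^{-1}\psi. \tag{19}$$
If $R^T\omega=(p_1,p_2)$, then
$$a+b=f+g-\frac{4p_1\cos\frac r2}{d_+},\qquad a-b=f-g-\frac{4p_2\sin\frac r2}{d_-}.$$
These formulas and (18) give the last column of the following table.

| $(f,g)$ | $\omega$ | $R^T\omega$ | $(a,b)$ |
|---|---|---|---|
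| $(1,1)$ | $-ie^{iw}+ie^{-iz}$ | $(2\sin\frac r2,\ 0)$ | $c^{1/2}(1,1)$ |
| $(1,-1)$ | $-ie^{iw}-ie^{-iz}$ | $(0,\ -2\cos\frac r2)$ | $c^{-1/2}(1,-1)$ |
| $(2w,2z)$ | $2(1-iw)e^{iw}+2(1+iz)e^{-iz}$ | $(4\cos\frac r2+2r\sin\frac r2,\ -2u\cos\frac r2)$ | $vc^{1/2}(1,1)+uc^{-1/2}(1,-1)$ |

Now substitute $w=W(\xi)$ and $z=Z(\zeta)$, where $W,Z$ are smooth functions on $\mathbb R$ bounded in modulus by $9/4$. Define
$$F(\xi,\zeta)=\int_0^\xi\phi(W)+\int_0^\zeta\psi(Z),\qquad
\Pi(\xi,\zeta)=\int_0^\xi f(W)+\int_0^\zeta g(Z)-K\cdot F.$$
By (19), $\Pi_\xi=aj_1$ and $\Pi_\zeta=bj_2$, where
$$j_1=1-W'\,\phi\cdot\Omega^{-1}F,\qquad j_2=1-Z'\,\psi\cdot\Omega^{-1}F.$$
The factors $j_1,j_2$ do not depend on $(f,g)$. Let $x$, $t$ and $y$ be the functions $\Pi$ for the three rows of the table, in that order. Then
$$dx=c^{1/2}(j_1\,d\xi+j_2\,d\zeta),\qquad dt=c^{-1/2}(j_1\,d\xi-j_2\,d\zeta),\qquad dy=v\,dx+u\,dt. \tag{20}$$

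Suppose that
$$\sup|F|\cdot\big(\sup|W'|+\sup|Z'|\big)\le C_*. \tag{21}$$
Then $c$, $j_1$ and $j_2$ all equal $1+O(1/\Lambda)$, uniformly. For $\Lambda$ large in terms of $C_*$, the derivative of
$$(\xi,\zeta)\mapsto\big(\tfrac{x+t}2,\tfrac{x-t}2\big)$$
is everywhere within $1/2$ of the identity. This map is therefore a diffeomorphism of $\mathbb R^2$. By (20), the identities $w_\zeta=0$ and $z_\xi=0$ become $w_t=cw_x$ and $z_t=-cz_x$. We have obtained a global smooth solution of (1).

### A periodic solution

Choose $\mu$ so large that $\int_0^{2\pi}\cos(2\tanh(\mu\sin\xi))\,d\xi<0$. This is possible because $\cos2<0$. By the intermediate value theorem and oddness, there is $\beta\in(0,2)$ such that $W_0(\xi)=\beta\tanh(\mu\sin\xi)$ satisfies
$$\int_0^{2\pi}e^{iW_0}\,d\xi=0,\qquad\int_0^{2\pi}W_0\,d\xi=0,\qquad|W_0|<2.$$
Let $\Theta$ be the periodic primitive of $e^{iW_0}$ with mean zero. Set $C_*=15\sup|\Theta|\,\sup|W_0'|$, and fix $\Lambda$ accordingly.

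Take $W=Z=W_0$. Then $F$ is $2\pi$-periodic in each variable and $|F|\le4\sup|\Theta|$, so (21) holds. The resulting solution $U$ is nonconstant and real-analytic.

Increasing $\xi$ by $2\pi$ translates $(t,x)$ by $(2\pi,2\pi)$. Increasing $\zeta$ by $2\pi$ translates it by $(-2\pi,2\pi)$. Thus $U$ is $4\pi$-periodic in both $t$ and $x$.

The classical solutions $U(nt,nx)$ have no entropy production. They generate a compactly supported Young measure that satisfies (2) and is not a Dirac mass. This proves part 1.

### Weak limits

Take
$$W(\xi)=W_0(n\xi)+h_1(\xi),\qquad Z(\zeta)=W_0(n\zeta)+h_2(\zeta).$$
Two integrations by parts give, uniformly in $\xi$,
$$\int_0^\xi e^{iW}=\frac1n\Big[\Theta(ns)e^{ih_1(s)}\Big]_{s=0}^{s=\xi}+O(n^{-2}),$$
and similarly for $Z$. For large $n$ we therefore have
$$\sup|F|\le\frac{5\sup|\Theta|}n,\qquad\sup|W'|+\sup|Z'|\le3n\sup|W_0'|.$$
So (21) holds with the same $C_*$. We obtain uniformly bounded global smooth solutions $(v_n,u_n)$ for the same stress.

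The vectors $K$ are bounded and $W_0$ has mean zero. Hence, uniformly on $\mathbb R^2$,
$$x=\xi+\zeta+O(\tfrac1n),\qquad t=\xi-\zeta+O(\tfrac1n),\qquad y=2\int_0^\xi h_1+2\int_0^\zeta h_2+O(\tfrac1n).$$
As functions of $(t,x)$, the potentials $y=y_n$ thus converge uniformly to
$$2\int_0^{(x+t)/2}h_1+2\int_0^{(x-t)/2}h_2.$$
By (20), $(v_n,u_n)=(\partial_xy_n,\partial_ty_n)$. This sequence therefore converges weak-star to $(\bar v,\bar u)$.

If $h_2=0$, then $\bar u_t-\sigma(\bar v)_x=(\bar v-\sigma(\bar v))_x$. This vanishes only if $\sigma(v)-v$ is constant on the range of $h_1$. When $h_1\not\equiv0$, that range is a nontrivial interval, whereas the zeros of $\sigma''$ are isolated. So the limit is not a weak solution. ∎
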